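\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{corollary}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{conjecture}[prop]{Conjecture}
\newtheorem{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\sat}{\mathrm{sat}}
\newcommand{\may}{\mathsf{May}}
\newcommand{\vir}{\mathsf{vir}}
\newcommand{\rhc}{r_{\mathrm{hc}}}
\newcommand{\tr}{\tilde\varrho}

\title{Mayer's theory of condensation\\ for a class of pair potentials}
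\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider classical particles in $\R^d$, $d\geq2$, with a slightly softened hard core and an attraction of large but fixed finite range. We prove that below a fixed temperature all reducible and all irreducible cluster integrals are positive. The Mayer and virial series converge exactly up to a first-order phase transition: their radii of convergence are the activity and the density of the saturated vapor. This confirms, for these potentials, the picture of condensation proposed by Mayer in 1937. The coefficients obey the droplet law uniformly in their order, so the condensation point is an essential singularity.
\end{abstract}

\section{Introduction}

Each coefficient of the Mayer and virial series involves finitely many particles, whereas condensation requires infinitely many. Mayer proposed that the series nevertheless locate the transition~\cite{mayer,mayerbook}. In his picture there is a temperature below which all cluster integrals are positive. Each series then has its first singularity on the positive axis, and this singularity is the saturated vapor.

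There are good reasons for doubt. For repulsive potentials the Mayer coefficients alternate in sign, and the radius of convergence is set by an unphysical singularity~\cite{groeneveld}. Yang and Lee pointed out that the series does not describe the condensed phase~\cite{yl}. For attractive potentials, Jansen~\cite{jansen} proved that each \emph{fixed} Mayer coefficient is eventually positive as the temperature goes to zero, and obtained the same for the irreducible integrals under a condition on ground states. She noted that positivity at all orders at one temperature is a much stronger claim, and asked when the radii of convergence fall short of the condensation point.

The difficulty appears already in the droplet approximation. Let $Z_N$ be the partition function of a droplet with $N$ particles and volume $N$. The droplet displaces vapor, so one expects
\begin{equation}\label{eq:intro}
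 \beta p(z)\approx\sum_N Z_Nz^N\exp\bigl(-N\beta p(z)\bigr).
\end{equation}
The last factor is close to $e^{-Nz}$. Its coefficients alternate, and once $N\gg1/z_\sat$ it is exponentially larger at $-z_\sat$ than at $z_\sat$. Such $N$ exist at every positive temperature.

We show that vacancies in the droplet overcome this factor. Removing a particle from a rigid ground state costs, on average, as much as creating a particle in the vapor. If the core is slightly soft, the neighbors of the vacancy relax and the cost is strictly smaller. Vacancies are then far more abundant than vapor particles. They give the droplet weight a binomial factor, which absorbs the oscillations of $e^{-Nz}$.

Our main result, Theorem~\ref{thm:main}, gives positivity and two-sided bounds for all coefficients of both series. Corollary~\ref{cor:radii} identifies the radii of convergence. The proof needs the phase transition together with a nearly sharp surface energy for droplets; we derive both in Sects.~\ref{sec:coarse}--\ref{sec:cond}, without knowing the structure of the dense phase. Sects.~\ref{sec:vac}--\ref{sec:pos} treat the coefficients.

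\section{Setting}

For a configuration $X=(x_1,\ldots,x_N)$ in $\R^d$ write $N(X)=N$ and $U(X)=\sum_{i<j}v(|x_i-x_j|)$. Let $E_N$ be the infimum of $U$ over $N$ particles, and $e_\infty=\inf E_N/N=\lim E_N/N$. With $z=e^{\beta\mu}$, set
\[
 \Xi_\Lambda=\sum_{N\geq0}\frac{z^N}{N!}\int_{\Lambda^N}e^{-\beta U(X)}\dd X,
 \qquad \beta p=\lim_{\Lambda\uparrow\R^d}\frac{\log\Xi_\Lambda}{|\Lambda|}.
\]
We write $\Xi_\Lambda(\cE)$ for the contribution of an event $\cE$, and $\PP_\Lambda(\cE)=\Xi_\Lambda(\cE)/\Xi_\Lambda$. The left and right derivatives of $p$ in $\mu$ are $\rho_-(\mu)$ and $\rho_+(\mu)$. The free energy $f(\beta,\rho)$ is the Legendre transform of $p$. For small $z$ and $\rho$,
\begin{equation}\label{eq:series}
 \beta p=z+\sum_{k\geq2}b_kz^k,\qquad
 \beta f=\rho(\log\rho-1)-\sum_{k\geq2}d_k\rho^k ,
\end{equation}
and the virial equation of state is $\beta p=\rho-\sum_{k\geq 2}(k-1)d_k\rho^k$.

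We use the notation of~\cite{jansen}. Thus $R^\may$ and $R^\vir$ are the suprema of the $z$ and $\rho$ for which the two identities~\eqref{eq:series} hold with absolutely convergent series, and $\rho^\may$ is the supremum of the density over $z<R^\may$. The first points of non-analyticity of $p$ and $f$ on the positive axis are $z_\sat=e^{\beta\mu_\sat}$ and $\rho_\sat$. Always $R^\may\leq z_\sat$ and $R^\vir,\rho^\may\leq\rho_\sat$.
\begin{quote}
\textbf{Question:} Can these inequalities be equalities? Is there a temperature below which all $b_k$ and $d_k$ are positive?
\end{quote}
For coefficients of bounded order we shall use the following.

\begin{theorem}[{\cite[Theorem 3.1 and Sect.~5]{jansen}}]\label{thm:jansen}
Let $v$ be stable, of finite range, continuous outside a hard core, and strictly negative just inside its range. For fixed $k$, as $\beta\to\infty$, $b_k$ is eventually positive and $\beta^{-1}\log b_k\to-E_k$. Moreover $d_k-b_k$ is a linear combination, with coefficients independent of $\beta$, of products $b_{k_1}\cdots b_{k_r}$ with $r\geq2$, $k_i\geq2$ and $\sum(k_i-1)=k-1$.
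\end{theorem}

\section{Results and a conjecture}

Let $d\geq2$ and $\alpha=1-1/d$. We choose the unit of length so that balls of diameter $\rhc$ have close-packing number density $1$.

\begin{assumption}[Softened hard core, wide attraction]\label{ass}
The potential is $v(r)=u(r)-\gamma^dJ(\gamma r)$, where:
\begin{itemize}
\item $J\geq0$ is Lipschitz and non-increasing, $J(r)>0$ if and only if $r<1$, and $\int_{\R^d}J(|x|)\dd x=1$.
\item $u=\infty$ on $[0,\rhc]$, $u$ is $C^1$ on $(\rhc,\infty)$, and $u(r)\to\infty$ as $r\searrow\rhc$.
\item For some $r_1\in(\rhc,(1+\delta)\rhc]$, $u'<0$ on $(\rhc,r_1)$ and $u=0$ on $[r_1,\infty)$.
\end{itemize}
\end{assumption}
An example is $u(r)=(r_1-r)_+^2/(r-\rhc)$ with $J(r)$ proportional to $(1-r)_+$. Put $J_\gamma(x)=\gamma^dJ(\gamma|x|)$. The surface energy of a ball $B_V$ of volume $V$ is
\[
 S(V)=\frac12\int_{B_V}\int_{\R^d\setminus B_V}J_\gamma(x-y)\,\dd y\,\dd x.
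\]
It is close to $V/2$ for $V\ll\gamma^{-d}$, and $S(V)\sim\sigma\gamma^{-1}V^\alpha$ as $V\to\infty$, where $\sigma>0$ depends only on $d$ and $J$.

The next three statements have the same quantifiers. \emph{Given $J$ and $\varepsilon\in(0,1/2)$, there is $\delta>0$ such that they hold for every $u$ as in Assumption~\ref{ass}, every $\gamma\leq\gamma_0$ and every $\beta\geq\beta_0$. Here $\gamma_0>0$ may depend on $u$, and $\beta_0$ on $u$ and $\gamma$.}

\begin{theorem}[Condensation]\label{thm:cond}
The density jumps at $\mu_\sat$ from $\rho_\sat$ to a value at least $1-\varepsilon$. As $\beta\to\infty$ at fixed $v$, $\mu_\sat\to e_\infty$ and $\rho_\sat/z_\sat\to1$.
\end{theorem}

\begin{theorem}[All coefficients are positive]\label{thm:main}
For every $k\geq2$, both $b_kz_\sat^k$ and $d_k\rho_\sat^k$ lie between
\[
 \exp\bigl(-(1+\varepsilon)\beta S(k)\bigr)\quad\text{and}\quad\exp\bigl(-(1-\varepsilon)\beta S(k)\bigr).
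\]
\end{theorem}

The point is that $\beta_0$ does not depend on $k$.

\begin{corollary}[Radii of convergence]\label{cor:radii}
The two series in~\eqref{eq:series} have radii of convergence exactly $z_\sat$ and $\rho_\sat$, and
\[
 R^\may=z_\sat,\qquad R^\vir=\rho^\may=\rho_\sat .
\]
Both series converge at the saturation point together with all their derivatives. Neither can be continued analytically through it.
\end{corollary}

\begin{remark}[Jansen's conjectures]
Positivity gives $b_kz_\sat^k\leq\rho_\sat$. Letting $\beta\to\infty$ yields $E_k\geq(k-1)e_\infty$, so the exponents $\nu^*$ and $\nu_1$ of~\cite{jansen} both equal $-e_\infty$. The logarithmic asymptotics conjectured there therefore hold for our potentials.
\end{remark}

\begin{remark}[Lattice gases and droplet models]
For attractive lattice gases, the circle theorem~\cite{yl} gives convergence of the activity series up to $z_\sat$. The essential singularity predicted by Fisher's droplet model~\cite{fisher} was proven on the lattice by Isakov~\cite{isakov} and by Friedli and Pfister~\cite{fp}. These results do not give the signs of the coefficients or the radius of the density series. In the continuum, general criteria such as~\cite{py} bound the radii from below, and the link with condensation has been studied non-rigorously, e.g.\ in~\cite{ushcats}. Lemma~\ref{lem:complex} below replaces the circle theorem: along a sequence of cubes, $\Xi_\Lambda$ has no zero in $|z|\leq z_\sat$.
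\end{remark}

\begin{remark}[Continuum phase transitions]
The limit $\gamma\to0$ was treated by Lebowitz and Penrose~\cite{lp}. Without such a limit, transitions have been proven for the Widom--Rowlinson model~\cite{ruelle}, for other many-body interactions~\cite{lmp,drc}, for a pair interaction tied to a grid of boxes~\cite{hjlp}, and for specially constructed radial pair potentials with a tail~\cite{oai}. We do not use these results.
\end{remark}

The wide attraction enters through the surface estimates, and the softness of the core through Lemma~\ref{lem:vac}. We prove nothing for an exact hard core, or for a short-range attraction. The vacancy mechanism does not seem to need a wide attraction, which suggests the following.

\begin{conjecture}
For the three-dimensional Lennard-Jones potential at sufficiently low temperature, all $b_k$ and $d_k$ are positive and Corollary~\ref{cor:radii} holds.
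\end{conjecture}

\section{Coarse-graining and surface terms}\label{sec:coarse}

\paragraph{Conventions.}
Parameters are chosen in the order $\delta,u,\gamma,\beta$. Constants $c,C>0$, and those in $O(\cdot)$ and $\asymp$, depend only on $d$ and $J$. Constants $c_\gamma,C_\gamma>0$ may also depend on $\delta,u,\gamma$, but not on $\beta$. We write $o(1)$ for a quantity that is as small as we like when $\delta$ is small, $\gamma$ is then small, and $\beta$ is then large. We write $o_\beta(1)$ for one that vanishes as $\beta\to\infty$ at fixed $v$. All bounds are uniform in volumes and particle numbers. Put $B=-e_\infty$; by Lemma~\ref{lem:gs}, $B=\frac12+O(\delta)$.

\paragraph{Cells and blocks.}
Partition $\R^d$ into cubic \emph{cells} of a large side $\ell=\ell(\delta)$, so that a cell holds at most $q=(1+\delta)\ell^d$ particles. A configuration in a cell is \emph{standard} if its particles are at distance at least $r_1$ from each other and from the boundary. For $\ell$ large there is an integer $q_0\geq(1-C\delta)q$ such that standard configurations of $n$ particles have positive measure for all $n\leq q_0$.

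We group cells into cubic \emph{blocks} of side $R\geq2/\gamma$; the value of $R$ is fixed in Lemma~\ref{lem:vac} and does not depend on $\beta$. Blocks are adjacent if their closures meet. Non-adjacent blocks do not interact. For a set $D$ of blocks, identified with its union, $\#D$ is the number of blocks and $\bar D$ is $D$ together with all adjacent blocks.

The \emph{profile} $\varrho_X(x)\in[0,1]$ is the number of particles in the cell of $x$, divided by $q$. The attractive field $\phi_X=\sum_iJ_\gamma(\cdot-x_i)$ satisfies
\begin{equation}\label{eq:phi}
 \ell|\nabla\phi_X|+\bigl|\phi_X-(1+\delta)J_\gamma*\varrho_X\bigr|\leq C\gamma\ell\min\bigl(1,\gamma^dN(X)\bigr).
\end{equation}
In particular $\phi_X\leq1+2\delta$. To \emph{reset} a cell with $n$ particles is to replace them by a standard configuration of $\min(n,q_0)$ particles. This removes all repulsion involving the cell. For $\mu\leq0$ it raises $U-\mu N$ by at most $C\delta\ell^d$, and it changes phase-space volume by a factor independent of $\beta$. Hence resetting prescribed cells costs at most a factor $\exp(C\delta\beta\ell^d)$ per cell in a partition function.

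For integrable $\varrho:\R^d\to[0,1]$ set
\[
 \vartheta_\varrho(h)=\int\varrho(x)\bigl(1-\varrho(x+h)\bigr)\dd x,\qquad
 \cP(\varrho)=\frac12\int J_\gamma(h)\vartheta_\varrho(h)\dd h,
\]
and $\cP(A)=\cP(\mathbf 1_A)$. By Lemma~\ref{lem:S},
\begin{equation}\label{eq:P}
 \cP(\varrho)\geq S\Bigl(\int\varrho\Bigr),\qquad\vartheta_\varrho(h)\leq C(1+\gamma|h|)\cP(\varrho).
\end{equation}
Let $A$ be a finite union of cells. By~\eqref{eq:P}, treating $J_\gamma(x-y)$ as constant on pairs of cells changes the attraction between $A$ and $A^c$ by $O(\gamma\ell\,\cP(A))$. We absorb such errors in $O(\delta\cP(A))$.

\paragraph{Two entropy estimates.}
For a law $\nu$ on configurations in $A$, let $\mathcal H(\nu)$ be its entropy with respect to $\sum_N\dd X/N!$, and $\cF(\nu)=\mathcal H(\nu)-\beta\nu(U-\mu N)$. Then $\log\Xi_A(\cE)$ is the maximum of $\cF$ over laws carried by $\cE$. We use Shearer's inequality~\cite{cgfs}: if a random union $A'$ of cells contains each cell of $A$ with the same probability $a$, then
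\begin{equation}\label{eq:shearer}
 \mathbb E\,\mathcal H(\nu|_{A'})\geq a\,\mathcal H(\nu).
\end{equation}
(Order the cells, use the chain rule, and condition on all earlier cells.)

\begin{lemma}\label{lem:lower}
Let $\rho$ be $\rho_-(\mu)$ or $\rho_+(\mu)$. There is a law $\nu$ on profiles in $A$, with constant mean $\rho/(1+\delta)$, such that for every partition of the profiles into classes $\cE$,
\begin{equation}\label{eq:lower}
 \sum_\cE\nu(\cE)\log\frac{\Xi_A(\cE)}{\nu(\cE)}\geq\beta p|A|-(1+C\delta)\beta\rho\,\cP(A).
\end{equation}
For a finite set $D$ of blocks,
\begin{equation}\label{eq:twosided}
 \beta p|D|-2\beta\rho_-\cP(D)\leq\log\Xi_D\leq\beta p|\bar D|+2\beta\rho_-\cP(\bar D).
\end{equation}
\end{lemma}

\begin{proof}
Restrict to $A$ the Gibbs measure of a large torus $\T$, of density $\rho_\T$. Apply~\eqref{eq:shearer} to a random translate of $A$. The restriction $\nu$ has at least the share $|A|/|\T|$ of the entropy, exactly this share of the particles, and at most this share of the repulsion. Its attraction falls short of its share by half the attraction between $A$ and $A^c$. Therefore
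\[
 \cF(\nu)\geq\frac{|A|}{|\T|}\log\Xi_\T-(1+C\delta)\beta\rho_\T\,\cP(A).
\]
The left side of~\eqref{eq:lower} is at least $\cF(\nu)$. Let $\T$ grow at points of differentiability of $p$, and let these points tend to $\mu$ from one side. As there are finitely many profiles, a subsequence gives~\eqref{eq:lower}. The trivial partition gives the first bound in~\eqref{eq:twosided}. For the second, use the last display with $A=\T\setminus\bar D$ and $\Xi_D\Xi_{\T\setminus\bar D}\leq\Xi_\T$.
\end{proof}

\begin{lemma}\label{lem:upper}
Let $\mu\leq0$, and let $\nu$ be a law on configurations in $A$ with $\cF(\nu)$ finite. Let $\hat\varrho$ be its mean profile and $\bar\varrho$ the average of $\hat\varrho$ over $A$. Then
\[
 \cF(\nu)\leq\beta p|A|-\frac\beta2\,\bar\varrho\int_A(2\hat\varrho-1)\,J_\gamma*\mathbf 1_{A^c}+C\delta\beta\,\cP(A).
\]
\end{lemma}

\begin{proof}
We cover a large torus with independent samples of $\nu$, as in Matheron's dead leaves model~\cite{matheron}. Each translate of $A$ by $\ell\Z^d$ carries its own sample and an independent uniform priority. Each cell takes its content from the translate of highest priority that covers it. Let $n$ be the number of cells of $A$, and $n_h$ the number of cells $a\subset A$ with $a+h\not\subset A$.

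A cell has a neighbor assigned to a different translate with probability at most $C\cP(A)/|A|$, by~\eqref{eq:P}. Resetting such cells shows that we may drop the repulsion between different translates, at a mean cost $C\delta\beta\cP(A)$ per volume $|A|$. We apply the variational principle given the priorities, and then average over them. Each cell of a translate is used with probability $1/n$. So per volume $|A|$ the entropy is at least $\mathcal H(\nu)$, by~\eqref{eq:shearer}. The repulsion is at most that of $\nu$. The particle number and the attraction within cells are those of $\nu$.

It remains to compute the attraction between cells at displacement $h\neq0$, in units of $q^2J_\gamma(h)$. Under $\nu$ it is $K_h=\sum_{a,a+h\subset A}\nu(\varrho(a)\varrho(a+h))$. Set
\[
 D_h=\sum_{a\subset A}\hat\varrho(a)\bigl(\mathbf 1_{a+h\not\subset A}+\mathbf 1_{a-h\not\subset A}\bigr).
\]
Then $D_h\leq2n_h$ and $K_h\leq n\bar\varrho-D_h/2$. Exactly $n+n_h$ translates cover at least one of two given cells. If the highest covers only one, the other cell is a uniformly chosen cell of an independent sample. The attraction per volume $|A|$ is thus $n(K_h+\bar\varrho D_h)/(n+n_h)$. It exceeds $K_h$ by
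\[
 \frac{n\bar\varrho D_h-n_hK_h}{n+n_h}\geq\frac{n\bar\varrho(D_h-n_h)+n_hD_h/2}{n+n_h}\geq\bar\varrho\,(D_h-n_h).
\]
Multiply by $\frac12\beta q^2J_\gamma(h)$ and sum over $h\in\ell\Z^d$.
\end{proof}

\section{Cluster sizes and condensation}\label{sec:cond}

A \emph{cluster} is the set of particles in a connected component $\Gamma$ of occupied blocks; $\Gamma$ is its \emph{support}. Let $\Lambda$ be a finite set of blocks and $Q\in\Lambda$. The pair $(\Lambda,Q)$ is \emph{admissible} if $Q$ is adjacent to every finite component of $\Lambda^c$. If we start from an admissible pair and delete the blocks of a connected set containing $Q$ one by one, in a connected order beginning at $Q$, every step is admissible.

A cluster $X$ of $N$ particles is \emph{compact} if, for a suitable constant $C_1$,
\begin{equation}\label{eq:compact}
 \vartheta_{\varrho_X}(h)\leq C_1(1+\gamma|h|)S(N)+C_1\sqrt\delta\,N\qquad\text{for all }h.
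\end{equation}

\begin{prop}[Surface energy of clusters]\label{prop:peierls}
There are $\rho_1=c_\gamma$ and $\theta_0=1-C\delta^{1/4}$ with the following property. Suppose $\mu\leq e_\infty+\delta$ and $\rho_-(\mu)\leq\rho_1$. For every admissible pair, the cluster $X$ at $Q$ satisfies
\[
 \PP_\Lambda\bigl(N(X)\geq N\bigr)\leq e^{-\theta_0\beta S(N)},\qquad
 \PP_\Lambda\bigl(N(X)=N,\ X\text{ not compact}\bigr)\leq e^{-1.9\beta S(N)}.
\]
\end{prop}

\begin{proof}
Put $\tau=\delta^{1/4}$ and fix $N\geq 1$. We associate with $X$ a function $\tr$, with $\varrho_X\leq\tr\leq1$ and $\int(\tr-\varrho_X)\leq C\sqrt\delta N$, such that for all $y$
\begin{equation}\label{eq:goal}
 \PP_\Lambda\bigl(N(X)=N,\ \cP(\tr)\geq y\bigr)\leq2e^{-(1-C\tau)\beta y}.
\end{equation}
This suffices. Indeed, by~\eqref{eq:P} we always have $\cP(\tr)\geq S(N)/(1+\delta)$, and $\cP(\tr)\leq2S(N)$ implies compactness.

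If $\cP(\varrho_X)\geq\sqrt\delta N$, take $\tr=\varrho_X$. By~\eqref{eq:phi}, $U-\mu N\geq\cP(\varrho_X)-C\delta N$. The probability density of $X$ is at most $z^Ne^{-\beta U}$, and clusters at $Q$ have phase-space volume at most $C_\gamma^N$. This settles these clusters. From now on $\cP(\varrho_X)<\sqrt\delta N$.

\emph{Step 1: filling small holes.} Let $A_0=\{\varrho_X>1-\tau\}$. By~\eqref{eq:P} with $h=0$, $|A_0|\geq N/2$ and $\int_{A_0}(1-\varrho_X)\leq C\sqrt\delta N$. A \emph{hole} is a component $H$ of the set of blocks not contained in $A_0$. Its \emph{rim} is $H\cap\bar\Gamma$. The rim is connected: it is the intersection of the closed connected sets $H$ and $H^c\cup\bar\Gamma$, which cover the unicoherent space $\R^d$. A finite hole with a rim of $s$ blocks has at most $Cs^2$ blocks.

Let $b(s)$ be the total size of the rims of size at least $s$. Let $s$ be the least positive integer such that $b(s)\geq c_\gamma Ns^{-4}$ or $s=N$. Let $O$ be the union of the finite holes that avoid $\bar Q$ and have rim size less than $s$. Then
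\[
 |O|\leq CR^d\sum_{s'<s}s'b(s')\leq\delta N
\]
if $c_\gamma$ is small. Admissibility implies $O\subset\Lambda$. Set $A=A_0\cup O$ and $D=\Gamma\cup O$. Let $\tr=1$ on $A$ and $\tr=\varrho_X$ elsewhere. Note that $\tr$ determines $A$ and $D$.

Let $\Sigma$ be the union of the rims of the remaining holes, and $N'$ the number of particles in $D\setminus A$. Since $\tr\leq1-\tau$ off $A$, Eq.~\eqref{eq:P} gives
\begin{equation}\label{eq:sizes}
 \cP(A)+N'\leq C\cP(\tr)/\tau,\qquad \cP(D)\leq C_\gamma\#\Sigma,\qquad\#\Sigma\leq C_\gamma\cP(\tr).
\end{equation}
The second bound uses $\bar D\setminus D\subset\Sigma$. For the third, each block of $\Sigma$ contains a cell with $\tr\leq1-\tau$ within distance $CR$ of a cell with $\tr\geq1/q$.

\emph{Step 2: the probability of $\tr$.} The blocks of $\bar D\setminus D$ are empty, so this probability is at most $\Xi_D(\cE)/\Xi_D$, where $\cE$ is the set of configurations in $D$ that produce $\tr$. Fix the $N'$ particles in $D\setminus A$; they have phase-space volume at most $C_\gamma^{N'}$. Apply Lemma~\ref{lem:upper} to the conditional Gibbs law in $A$, given these particles and $\cE$. It has $\bar\varrho\geq1-C\sqrt\delta$. Also $\hat\varrho\geq1-\tau$ within distance $1/\gamma$ of $A^c$, because $O$ is surrounded by blocks in $A_0$. Now add the energy of the $N'$ particles, dropping their repulsion and using $-\mu\geq\frac12-C\delta$. We obtain
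\begin{align*}
 \beta^{-1}\log\Xi_D(\cE)\leq p|A|&-\frac12\int_A\int_{A^c}J_\gamma(x-y)\bigl(2\hat\varrho(x)-1\bigr)\bigl(1-\tr(y)\bigr)\dd y\,\dd x\\
 &-\frac12\int_{A^c}\int_{A^c}J_\gamma(x-y)\tr(x)\bigl(1-\tr(y)\bigr)\dd y\,\dd x\\
 &+C\sqrt\delta\,\cP(A)+C\delta N'.
\end{align*}
By~\eqref{eq:sizes} this is at most $p|D|-(1-C\tau)\cP(\tr)$. For $\rho_1$ small, \eqref{eq:twosided} and~\eqref{eq:sizes} give $\beta^{-1}\log\Xi_D\geq p|D|-\tau\cP(\tr)$. So $\tr$ has probability at most $\exp(-(1-C\tau)\beta\cP(\tr))$.

\emph{Step 3: counting.} On each component of $\Sigma^c$, $\tr$ is identically $0$ or $1$. Hence $\Sigma$ leaves at most $C_\gamma^{\#\Sigma}$ choices for $\tr$. Fix $s$ and group the blocks into cubes of $L=s^4$ blocks per side. The connected set $\bar\Gamma$ meets at most $C(1+N/L)$ cubes, which can be chosen in $e^{C(1+N/L)}$ ways. At most $3^d+1$ rims in $\Sigma$ have size less than $s$, and each of these has at most $(CN)^d$ locations. The other rims are connected sets of size at least $s$ in the chosen cubes. For a large constant $K$,
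\[
 \sum_\Sigma e^{-K\#\Sigma}\leq(CN)^C\exp\Bigl(C(1+N/L)\bigl(1+L^de^{-Ks/2}\bigr)\Bigr)\leq(CN)^Ce^{CNs^{-4}}.
\]
The choice of $s$ gives $Ns^{-4}\leq C_\gamma\#\Sigma$. The rim of the infinite hole has at least $(\#\Gamma)^{1/d}$ blocks, so $\log(CN)\leq C_\gamma\#\Sigma$. With~\eqref{eq:sizes}, $\sum_{\tr}e^{-\tau\beta\cP(\tr)}\leq1$ for large $\beta$. This proves~\eqref{eq:goal}.
\end{proof}

We may assume $1-\theta_0\geq\delta^{1/4}$. Put $\theta_1=1-4(1-\theta_0)$ and $\theta=1-5(1-\theta_0)$. Define
\[
 \mu_*=\sup\{\mu\leq e_\infty+\delta\mid\rho_-(\mu)\leq\rho_1\},\qquad z_*=e^{\beta\mu_*},\qquad\rho_*=\rho_-(\mu_*).
\]
Stability gives $\beta p\leq e^{\beta(\mu-e_\infty)}$, so by convexity $\mu_*\geq e_\infty-o_\beta(1)$. As $\rho_-$ is left-continuous, Prop.~\ref{prop:peierls} applies at $\mu_*$. It yields $\rho_*\leq e^{-\beta/3}$. It also yields $\beta p(\mu_*)\leq e^{-\beta/3}$, since $\Xi_{\Lambda\setminus Q}/\Xi_\Lambda$ is the probability that $Q$ is empty. For fixed $\mu>e_\infty$, on the other hand, an array of large near-minimizers shows that $\beta p\to\infty$. Therefore
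\begin{equation}\label{eq:mustar}
 \mu_*=e_\infty+o_\beta(1),\qquad\rho_+(\mu_*)\geq\rho_1.
\end{equation}
From now on all probabilities are taken at $\mu_*$.

A \emph{ball} $W$ of volume $V\geq\gamma^{-d}$ is the union of the cells that meet a Euclidean ball of volume $V$ centered in $\ell\Z^d$. Then $\cP(W)=(1+o(1))S(V)$. Let $\cW$ be the set of blocks meeting $W$. Call $Q\in\cW$ a \emph{boundary block} if $\bar Q\not\subset W$. The number of blocks within distance $CR$ of $\partial W$ is at most $C(1+V^\alpha R^{1-d})=o(S(V))$.

\begin{lemma}[Filling a ball]\label{lem:ball}
We have $\rho_+(\mu_*)=1+o(1)$. For each ball there is an event $\cG$, depending only on the particles in $W$, with two properties. On $\cG$ these particles contain a cluster of $(1+o(1))V$ particles that occupies all boundary blocks. For every $n\geq0$ and every configuration $\xi$ outside $W$, the number $N_W$ of particles in $W$ satisfies
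\[
 \PP(N_W\geq n\mid\xi)\leq\exp\Bigl(\beta\bigl[S(V)-S(n)+o(S(V))\bigr]\Bigr)\,\PP(\cG\mid\xi).
\]
\end{lemma}

\begin{proof}
\emph{Upper bound.} Reveal the clusters in $\cW$ one by one, always starting from a block adjacent to the complement of the unexplored region. There are at most $CV$ steps, and Prop.~\ref{prop:peierls} applies to the number $N_i$ of particles found in each. With $t=\theta_1\beta S(n')/n'$, the conditional mean of $e^{t\min(N_i,n')}$ is at most $1+t\sum_je^{-(\theta_0-\theta_1)\beta S(j)}\leq1+te^{-c_\gamma\beta}$. Chebyshev's inequality and~\eqref{eq:twosided} give, for $V/\beta\leq n'\leq 2V$,
\begin{equation}\label{eq:many}
 \log\Xi_W\Bigl(\sum_i\min(N_i,n')\geq n\Bigr)\leq\beta p|W|-\theta_1\beta S(n')\frac n{n'}+o_\beta(1)\beta S(V).
\end{equation}
Taking $n'=n$ we find
\begin{equation}\label{eq:U}
 \log\Xi_W(N_W\geq n)\leq\beta p|W|-\theta_1\beta S(n)+o_\beta(1)\beta S(V).
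\end{equation}
For $n<V/\beta$ this follows from~\eqref{eq:twosided} alone.

\emph{The dense phase.} Use~\eqref{eq:lower} with $\rho=\rho_+$ and the partition by $N_W$, and let $V\to\infty$ at fixed $\beta$. For $a>0$, the weight of $N_W\geq(\rho_++a)V$ is exponentially smaller in $V$ than $e^{\beta p|W|}$. This follows from~\eqref{eq:twosided} at a slightly larger $\mu$. So~\eqref{eq:lower} forces the $\nu$-probability of this event to vanish. As the mean density is $\rho_+$, we get $N_W/V\to\rho_+$ in $\nu$-probability. Then~\eqref{eq:lower} and~\eqref{eq:U} give $\theta_1\rho_+^\alpha\leq(1+o(1))\rho_++o_\beta(1)$. Since $\rho_1\leq\rho_+\leq1$, this implies $\rho_+=1+o(1)$.

\emph{Lower bound.} Return to any $V\geq\gamma^{-d}$. Let $\cG_1$ be the event that the average of $1-\varrho$ is $o(1)$, both over $W$ and over its boundary layer of width $2/\gamma$. By Markov's inequality we can choose the tolerance so that $\nu(\cG_1)=1-o(1)$. Use~\eqref{eq:lower} for the partition $\{\cG_1,\cG_1^c\}$, and~\eqref{eq:U} with $n=0$ for $\cG_1^c$. This gives
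\begin{equation}\label{eq:L}
 \log\Xi_W(\cG_1)\geq\beta p|W|-(1+o(1))\beta S(V).
\end{equation}
For fixed $a>0$ and $n'=(1-a)V$ we have $S(n')/n'\geq(1+c(a))S(V)/V$, by Lemma~\ref{lem:S}. So by~\eqref{eq:many} we may also require a cluster of $(1-o(1))V$ particles.

Reset the outermost cells of $W$. Next consider the blocks of $\cW$ that meet an outer spherical shell of width $CR$, or a radius through a block of the large cluster. They form a connected set of $o(S(V))$ blocks, chosen in at most $CV$ ways. In each empty one, add a standard particle in a cell of $W$; this costs a factor $C_\gamma/z_*$ per block. The resulting event $\cG$ has the first property and still satisfies~\eqref{eq:L}.

Finally insert $\xi$. The boundary layer has volume at most $CS(V)$. So the attraction between $\xi$ and any configuration in $W$ is at most $\int_W\phi_\xi+o(S(V))$. On $\cG$ it is at least $\int_W\phi_\xi-o(S(V))$, and there is no repulsion with $\xi$. Comparing~\eqref{eq:U} with~\eqref{eq:L} gives the claim.
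\end{proof}

\section{Vacancies}\label{sec:vac}

Let $I(x)=U(X\setminus x)-U(X)$ be the binding energy of a particle $x\in X$.

\begin{lemma}[Vacancies are cheaper than vapor particles]\label{lem:vac}
There are $\eta\in(0,\delta)$ and $K_0\geq 2$, independent of $\gamma$, such that the following holds for $R=\ell\lceil K_0/(\gamma\ell)\rceil$. In any configuration of finite energy and any occupied block $Q$, one can delete a particle of $Q$ and translate at most one other within $Q$, by a vector from a fixed finite set, so that $U$ increases by at most $2B-5\eta$.
\end{lemma}

\begin{proof}
Put $\rho_0=(\rhc/r_1)^d$. Periodic packings with spacing $r<r_1$ show that $\liminf_{\gamma\to0}2B\geq(\rhc/r)^d-Cu(r)$. Since $u'(r_1)=0$, there is $a>0$ such that $2B\geq\rho_0+4a$ for small $\gamma$. Choose $r_2\in(\rhc,r_1)$ with $(\rhc/r_2)^d\leq\rho_0+a$. Call a particle \emph{compressed} if it has a neighbor within distance $r_2$. For small $\gamma$, the other particles contribute at most $\rho_0+2a$ to $\phi_X$.

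Let $5\eta\leq a$. We may assume $I(x)>2B-5\eta$ for all particles of $Q$, as otherwise a deletion suffices. Then each of them has repulsive energy at most $C\delta$ and satisfies $J_\gamma*(1-\varrho_X)(x)\leq C\delta$. So every Euclidean ball of radius $1/(100d\gamma)$ within distance $1/(2\gamma)$ of such a particle is occupied. Proceeding in small steps, we find that all balls of this radius in $Q$ are occupied. Each particle of $Q$ has at least $ca\gamma^{-d}$ compressed particles within range. Hence $Q$ contains at least $caR^d$ compressed particles at distance at least $1/\gamma$ from $\partial Q$.

Stability, applied to $X\cap Q$, gives
\[
 \sum_{x\in X\cap Q}\bigl(I(x)-2B+5\eta\bigr)\leq C(\eta+1/K_0)R^d.
\]
All terms are positive. So two of those compressed particles, $x$ and $x'$ with $|x-x'|>3r_1$, have $I\leq2B+C(\eta+1/K_0)/a$. Let $y$ be a neighbor of $x$ within distance $r_2$. The repulsive forces on $y$ in $X\setminus x$ and in $X\setminus x'$ differ by $|u'(|x-y|)|$. The bound on the repulsive energy keeps all distances from $y$ away from $\rhc$. Thus one of the two forces is bounded below, and $u'$ is uniformly continuous in the relevant range. In that configuration, a small fixed step of $y$ along a coordinate axis lowers the repulsion by some $a'>0$ independent of $\eta,K_0,\gamma$. The step changes the attraction by $O(\gamma)$. Choose $\eta$ and $1/K_0$ small compared with $aa'$.
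\end{proof}

Introduce the scales
\[
 \epsilon=e^{-\beta(B-\eta)},\qquad\kappa=e^{\eta\beta}\epsilon,\qquad\kappa_1=e^{2\eta\beta}\epsilon .
\]
A block is \emph{crowded} if it holds more than $1+1/\delta$ particles. It is \emph{exposed} if, in addition, one of them has $I\leq\frac12+\frac1{500}$. Set $p_Q=e^{-\beta/200}$ for exposed blocks, $p_Q=e^{3\eta\beta}\epsilon$ for other crowded blocks, and $p_Q=0$ otherwise.

Given the particles outside $Q$, let $Z_m$ be the Gibbs weight at $z_*$ of $m$ particles in $Q$. Let $Z_m'$ be the same integral with $p_Q$ inserted. Deleting a weakly bound particle, or using Lemma~\ref{lem:vac}, we find
\[
 Z_m'\leq C_\gamma z_*\bigl(e^{\beta(1/2+1/500-1/200)}+e^{\beta(B-\eta)}\bigr)Z_{m-1}\leq Z_{m-1}/6 .
\]
This lets us extract a Bernoulli part from the particle number, a device from local limit theory~\cite{mcdonald}. Give each block an independent fair coin and an independent uniform variable. A block is \emph{selected} if its coin shows heads and all adjacent coins show tails. A selected block with $m$ particles uses its uniform variable to receive the mark $+$ with probability $p_Q$, and the mark $-$ with probability $3Z_{m+1}'/Z_m$. With probability at least $1/3$ it gets no mark.

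To a cluster $X$ with support $\Gamma$ and $n_\pm$ marks $\pm$ we assign the \emph{polymer}
\[
 \omega=(\Gamma,N,n),\qquad N=N(X)-n_+,\qquad n=n_++n_- .
\]
We call $N$ its \emph{size}. Note that $\#\Gamma\leq N$ and $n\leq\delta N$. Let $a_\omega\geq0$ be the total weight at $z_*$ of the marked clusters that give $\omega$. Then the weight of all clusters with support $\Gamma$, at activity $z=z_*\zeta$, is
\begin{equation}\label{eq:bernoulli}
 \sum_{N,n}w_\omega(\zeta),\qquad w_\omega(\zeta)=a_\omega\zeta^NT(\zeta)^n,\qquad T(\zeta)=\frac{3+\zeta}4 .
\end{equation}
Indeed, given the coins and the contents of the unselected blocks, the selected blocks are independent. In each, the outcomes ``$m$ particles, mark $+$'' and ``$m-1$ particles, mark $-$'' have total weight $4Z_m'\zeta^{m-1}T(\zeta)$.

A cluster is \emph{dilute} if at most a tenth of its particles lie in crowded blocks. Then $U\geq-N(X)/4$. So dilute clusters of $N$ particles through a given block have total weight at most $e^{-\beta N/5}$.

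\begin{lemma}[Few marks are unlikely]\label{lem:marks}
Let $X$ be a non-dilute cluster with $N(X)\geq e^{\beta/30}$. For integers $1\leq n_0\leq4(\kappa_1N(X)+N(X)^{1/4})$,
\[
 \PP(n<n_0\mid X)\leq e^{-n_0}\,\PP(4n_0\leq n_+\leq5n_0,\ n_-\leq n_0\mid X).
\]
\end{lemma}

\begin{proof}
There are at least $c_\gamma N(X)$ crowded blocks. By the Loomis--Whitney inequality, there are $c_\gamma N(X)^{1/2}$ widely separated parallel lines through particles of crowded blocks. Slide a Euclidean ball of radius $K/\gamma$ from infinity along each line until it touches such a particle. That particle has $I\leq\frac12+C/K+o(1)$, since uncrowded blocks contribute $O(\gamma^d/\delta)$ to $\phi_X$. For a large constant $K$ we obtain $c_\gamma N(X)^{1/2}$ exposed blocks.

Take the better of these two families and thin it out. We get $M$ blocks at mutual distance at least five blocks, each with $p_Q\geq p_0$, where $n_0/(Mp_0)=o_\beta(1)$. For a subfamily $\mathcal I$ of $4n_0$ blocks, let $\cE_{\mathcal I}$ be the following event. The blocks of $\mathcal I$ are selected and marked $+$; the uniform variables of the other blocks within distance two of $\mathcal I$ give no mark; and there are fewer than $n_0$ marks elsewhere. The last condition is independent of the first two. Hence $\PP(\cE_{\mathcal I}\mid X)\geq(cp_0)^{4n_0}\PP(n<n_0\mid X)$. Each $\cE_{\mathcal I}$ implies the event on the right of the lemma, and an outcome lies in at most $2^{5n_0}$ of them. Sum over the at least $(M/4n_0)^{4n_0}$ subfamilies.
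\end{proof}

\section{The gas at complex activity}\label{sec:complex}

By~\eqref{eq:bernoulli}, $\Xi_\Lambda$ is the partition function of polymers with disjoint, non-adjacent supports. For real $m\geq1$, multiply the weight of each polymer of size $N$ by $\min(1,(m+1-N)_+)$. Thus polymers of size $N$ are switched on as $m$ goes from $N-1$ to $N$. We indicate this truncation by a superscript $m$; the value $m=\infty$ is the original gas. Truncation of large droplets goes back to~\cite{isakov,zahradnik}, and the induction on the volume below follows Dobrushin~\cite{dobrushin}.

Put $t_m=\beta S(\lceil m\rceil)/\lceil m\rceil$ and $r=e^{\theta_1t_m}$. Let $m_\beta$ be the least integer with $t_m\leq1/10$; it is of order $\beta^d$. For an admissible pair let $f^m=\log(\Xi^m_\Lambda/\Xi^m_{\Lambda\setminus Q})$. Write the infinite-volume density as $\rho^m(\zeta)=z_*\zeta e^{g^m(\zeta)}$.

\begin{lemma}[No zeros]\label{lem:complex}
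If $m_\beta\leq m<\infty$, then $f^m$ and $g^m$ are analytic on
\[
 \Omega=\{\zeta\mid|\zeta+\kappa|\leq r+\kappa\}.
\]
There $f^m$ and its first two derivatives are bounded by $\epsilon$, and $g^m$ and its first two derivatives by $C\epsilon$. Moreover $|f^m(1)-f^\infty(1)|\leq\epsilon t_m$.

If $m<m_\beta$, then $f^m$ and $g^m$ are analytic and bounded by $e^{-c_\gamma\beta}$ on $|\zeta|\leq r$.
\end{lemma}

\begin{proof}
We use induction on $\#\Lambda$, based on
\begin{equation}\label{eq:rec}
 e^{f^m}=1+\sum_{\omega:\,Q\in\Gamma\subset\Lambda}w_\omega^m\,e^{-F^m},\qquad
 F^m=\log\frac{\Xi^m_{\Lambda\setminus Q}}{\Xi^m_{\Lambda\setminus\bar\Gamma}}.
\end{equation}
Here $F^m$ is a sum of at most $3^dN$ functions $f^m$ for smaller admissible pairs. Also $a_\omega e^{-F^\infty(1)}$ is at most twice the probability of $\omega$.

Let $m\geq m_\beta$ and $\zeta\in\Omega$, and put $\Delta=r-\operatorname{Re}\zeta\in[0,3]$. Then $|\zeta|^2\leq r^2+2\kappa\Delta$, with equality on $\partial\Omega$. Consequently
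\[
 |\zeta|\leq re^{\kappa\Delta},\qquad|T(\zeta)|\leq re^{-c\Delta},\qquad|\zeta-r|^2\leq3\Delta .
\]
As $F^m$ is real on the real axis, Taylor's formula gives $|\operatorname{Re}F^m(\zeta)-F^m(r)|\leq C\epsilon N\Delta$. Furthermore $|F^m(r)-F^\infty(1)|\leq C\epsilon Nt_m$. Therefore
\begin{equation}\label{eq:term}
 \bigl|w_\omega e^{-F^m}\bigr|\leq a_\omega e^{-F^\infty(1)}\,e^{(\theta_1+2\delta)t_mN}\,e^{\Delta(2\kappa N-cn)}.
\end{equation}
The first two derivatives obey the same bound times $CN^2$.

The last factor is at most $2$ if $n\geq\kappa_1N$ or $N\leq e^{\beta/20}$. Otherwise it is at most $e^{6\kappa N}$. It is then compensated by Lemma~\ref{lem:marks} with $n_0=\lceil\kappa_1N\rceil$, or by the bound on dilute clusters. By Prop.~\ref{prop:peierls}, the terms of size $N\leq\lceil m\rceil$ thus sum to at most
\[
 C\exp\bigl((\theta_1+2\delta)t_mN-\theta_0\beta S(N)\bigr),\qquad\text{where }t_mN\leq\min\bigl(N/10,\beta S(N)\bigr).
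\]
The sum over $N\geq3$ is at most $e^{-1.4\beta}$, even with a factor $N^3$. Sizes $1$ and $2$ contribute at most $C_\gamma z_*$ and $C_\gamma z_*^2e^{\beta\gamma^dJ(0)}$. All this is $o_\beta(1)\epsilon$, which proves the bounds on $f^m$ and its derivatives. Comparing~\eqref{eq:rec} for $m$ and $\infty$ at $\zeta=1$ gives a difference of at most
\[
 C\sum_{N\leq\lceil m\rceil}e^{-\theta_0\beta S(N)}\bigl(e^{C\epsilon Nt_m}-1\bigr)+Ce^{-\theta_0\beta S(m)}=o_\beta(1)\,\epsilon t_m .
\]
This closes the induction.

Since the range is finite, each Taylor coefficient of $\log(\Xi^m_\Lambda/\Xi^m_{\Lambda\setminus\bar\Gamma})$ is constant for large cubes $\Lambda$. By Vitali's theorem these functions have a limit $F_\Gamma^m$, and the pressures have a limit $p^m$. Differentiating $\log\Xi^m_\Lambda$ gives
\begin{equation}\label{eq:deriv}
 \rho^m=R^{-d}\sum_\omega\zeta(w_\omega^m)'e^{-F_\Gamma^m},\qquad
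 \partial_m(\beta p^m)=R^{-d}\sum_{\omega:\,N=\lceil m\rceil}w_\omega e^{-F^m_\Gamma},
\end{equation}
with sums over polymers modulo block translations. In $\rho^m/(z_*\zeta)$ the term $N=1$ is $1+O(\epsilon)$. The other terms sum to $O(\epsilon)$ by the bounds above, because $\gamma^dJ(0)<\eta$. This proves the claim on $g^m$.

For $m<m_\beta$ the induction hypothesis gives $|F^m|\leq1$. So the sum in~\eqref{eq:rec} is at most $C\sum_Ne^{-(\theta_0-\theta_1-\delta)\beta S(N)}$. In $\rho^m/(z_*\zeta)$, the terms of size $N\geq2$ sum to at most
\[
 CN\exp\Bigl(-\beta\bigl[(\theta_0-\theta_1-\delta)S(N)+\theta_1S(N)/N-B-o_\beta(1)\bigr]\Bigr).
\]
For $N\leq1/\gamma$ we have $S(N)/N=\frac12+O(\gamma)$, and the bracket is at least $1-\theta_0-C\delta>0$. For larger $N$ its first term is large. There are only $C_\gamma\beta^d$ sizes to sum over.
\end{proof}

For a cube of blocks, $\Xi_\Lambda=\Xi_\Lambda^m$ when $m$ is large. So $|\log\Xi_\Lambda|\leq\epsilon\,\#\Lambda$ on $|z|\leq z_*$, and the Mayer series converges to $\beta p$ for $|z|<z_*$. For $m'>m$, the functions $g^m$ and $g^{m'}$ agree up to order $\lfloor m\rfloor-1$. Schwarz's lemma and telescoping give
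\begin{equation}\label{eq:gconv}
 |g^m-g^\infty|\leq e^{-\beta S(m)/2}\quad\text{on }|\zeta|\leq1,\qquad m\geq m_\beta .
\end{equation}
Likewise $F_\Gamma^m\to F_\Gamma^\infty$. The first derivatives converge too, by the bounds on second derivatives. In particular
\begin{equation}\label{eq:rhostar}
 \rho_*=z_*e^{g^\infty(1)}=z_*(1+O(\epsilon)).
\end{equation}

\paragraph{A common form for the two series.}
In the \emph{Mayer case} put $\zeta^m(s)=s$ and $\Phi^m=\beta p^m$. In the \emph{virial case} let $\zeta=\zeta^m(s)$ solve $\rho^m(\zeta)=\rho_*s$, and put
\[
 \Phi^m(s)=\beta p^m(\zeta)+\rho_*s\,\bigl(g^m(\zeta)-1\bigr).
\]
This is $\rho(\log\rho-1)-\beta f$ for the truncated gas. Let $c_k^m=[s^k]\Phi^m$ be the $k$-th Taylor coefficient. For $m\geq k\geq2$ it equals
\[
 c_k:=b_kz_*^k\ \text{ (Mayer case)},\qquad c_k:=d_k\rho_*^k\ \text{ (virial case)}.
\]
In both cases $\partial_m\Phi^m(s)=(\partial_m\beta p^m)(\zeta^m(s))$; in the virial case this is the stationarity of the Legendre transform.

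The function $\zeta^m$ is analytic on $|s|\leq e^{\theta t_m}$, with values in the domain of Lemma~\ref{lem:complex}. To see this for $m\geq m_\beta$, note that on $\partial\Omega$
\[
 |\rho^m(\zeta)|\geq\rho^m(r)\,e^{(c\kappa-C\epsilon)\Delta}\geq\rho^m(r)>\rho_*e^{\theta t_m},
\]
where the last step uses~\eqref{eq:gconv}. Since $\rho^m$ has exactly one zero in $\Omega$, Rouch\'e's theorem applies. For $m<m_\beta$ use the circle $|\zeta|=r$. As $|\Phi^m|\leq C$, Cauchy's estimate gives
\begin{equation}\label{eq:cauchy}
 |c_k^m|\leq Ce^{-\theta t_mk},\qquad\text{in particular}\qquad|c_k|\leq Ce^{-\theta\beta S(k)}.
\end{equation}

With $\zeta=\zeta^m(s)$, write $w_\omega(\zeta)e^{-F_\Gamma^m(\zeta)}=a_\omega s^NT(s)^ne^{G(s)}$, where
\[
 G(s)=\sum_jG_js^j=N\log\frac\zeta s+n\log\frac{T(\zeta)}{T(s)}-F_\Gamma^m(\zeta).
\]
Integrating~\eqref{eq:deriv} from an integer $m_0\leq k$ yields the exact version of~\eqref{eq:intro}:
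\begin{equation}\label{eq:master}
 c_k=c_k^{m_0}+R^{-d}\int_{m_0}^k\sum_{\omega:\,N=\lceil m\rceil}a_\omega\,[s^{k-N}]\bigl(T^ne^G\bigr)\,\dd m .
\end{equation}
The coefficient $G_j$ is the same for all truncations $m\geq j+1$, and $\theta jt_{j+1}\geq0.9\beta S(j)$. Apply Cauchy's estimate with the truncation $\min(m,j+1)$, and then with $\min(m,\max(j+1,m_\beta))$. For $j\geq1$ we obtain
\begin{align}
 |G_j|&\leq CNe^{-0.9\beta S(j)}&&\text{if }n=0,\label{eq:G1}\\
 |G_j|&\leq C\epsilon Ne^{-\psi(j)}&&\text{if }m\geq m_\beta,\label{eq:G2}
\end{align}
where $\psi(j)=\min(j/20,\beta S(j)/2)$.

\begin{remark}
For $m\leq e^{\beta/20}-1$ the marks play no role in~\eqref{eq:term}. In this range everything above also holds with no marks at all, that is, with $n=0$ and $N=N(X)$.
\end{remark}

\section{Growing a droplet}\label{sec:grow}

Fix $k$. To use~\eqref{eq:master} we must compare droplets of sizes close to $k$, much more precisely than Prop.~\ref{prop:peierls} does.

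If $k\leq e^{\beta/25}$, we use no marks and put $Y=N$. If $k>e^{\beta/25}$, we use marks and put
\[
 Y=\lambda\bigl(N+n/4-(F_\Gamma^\infty)'(1)\bigr),\qquad\lambda=\lim_{m\to\infty}(\zeta^m)'(1)=1+O(\epsilon).
\]
Up to the factor $\lambda$, this is the mean particle number of the polymer minus that of the vapor it displaces. Always $Y=(1+o(1))N(X)$. Let $\pi$ be the infinite-volume intensity of marked clusters per block, so that $\pi(\omega)=a_\omega e^{-F_\Gamma^\infty(1)}$. Set
\[
 \Pi(y)=\pi(\lceil Y\rceil=y)+e^{-1.8\beta S(k)}.
\]
Given a small constant $a_0>0$, let $j_0=a_0\gamma^{-d}$ if $k\leq e^{\beta/25}$, and $j_0=k^{1/10}$ otherwise. Put $\Pi^*=\max_{0\leq i\leq j_0}\Pi(k-i)$.

\begin{lemma}\label{lem:grow}
There is $a_1\in(0,1/100)$, depending only on $a_0,d,J$, such that for $k\geq2\gamma^{-d}$:
\begin{enumerate}
\item $\Pi(k-j)\leq e^{a_0\beta S(j)}\Pi^*$ for all $0\leq j\leq a_1k$.
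\item $\Pi(k-j)\geq e^{-(1+o(1))\beta S(k)}$ for some $0\leq j=o(k)$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. Let $j>j_0$ and $V=Kj$, with a large constant $K\geq1/a_0$. By Prop.~\ref{prop:peierls}, the non-compact clusters with $\lceil Y\rceil=k-j$ have intensity at most $e^{-1.8\beta S(k)}$. For a compact cluster, average~\eqref{eq:compact} over $h\in B_V$. This shows that on some translate of $B_V$
\begin{equation}\label{eq:fullball}
 \text{the average of }1-\varrho_X\text{ is at most }C(V/k)^{1/d}+o(1).
\end{equation}
If $a_1$ is small in terms of $K$, some ball of volume $V$ therefore contains at least $V-j/2$ particles of $X$. Move it to infinity in steps of length $\ell$. Each step changes this number by $o(j)$. So some ball $W$ contains $V-\frac34j+o(j)$ particles of $X$. There are only $C_\gamma$ balls modulo block translations, so we may fix $W$ at the price of this factor.

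Work in a large cube. Let $\cE$ be the event that there is such a cluster $X$, necessarily unique, and that no other cluster meets the blocks within distance $CR$ of $\partial W$. These blocks form a connected set that meets $\Gamma$. Emptying them one by one shows that, given $X$, the second requirement has probability at least $e^{-o(S(V))}$.

Fix the coins, the uniform variables, and a configuration $\xi$ outside $W$ that is compatible with $\cE$. Replace the content of $W$ by any configuration in $\cG$. Since all boundary blocks are occupied, the large cluster $X'$ of the new configuration contains $X\setminus W$. By the second requirement it contains no other particle outside $W$. Hence $N(X')=N(X)+\frac34j+o(j)$. Supports and marks change only in $\bar\cW$, which has $o(V)$ blocks. Passing through the union of the two supports shows that $(F_\Gamma^\infty)'(1)$ changes by $O(\epsilon V)$. Thus $X'$ has $k-j/2\leq\lceil Y\rceil\leq k$.

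Apply Lemma~\ref{lem:ball} with $n=V-j$, and let the cube grow. As $S(V)-S(V-j)\leq S(V)/K$, we get
\[
 \Pi(k-j)\leq C_\gamma k^3\,e^{2\beta S(Kj)/K}\max_{0\leq i\leq j/2}\Pi(k-i).
\]
Here $C_\gamma k^3=e^{o(\beta S(j))}$ and $S(Kj)/K\leq C(a_0)K^{-1/d}S(j)$. Iterate until $i\leq j_0$. Since $\sum_iS(2^{-i}j)\leq CS(j)$, a large $K$ gives the claim.

2. Take a ball of volume $(1-o(1))k$, slightly less than $k$. Require the blocks near its boundary to be empty, and apply Lemma~\ref{lem:ball} with $n=0$. On $\cG$ there is a cluster with $(1-o(1))k\leq\lceil Y\rceil\leq k$. Choosing its position and the value of $\lceil Y\rceil$ costs at most $C_\gamma k^3$.
\end{proof}

\section{Positivity of the coefficients}\label{sec:pos}

We prove that in both cases, for all $k\geq2$,
\begin{equation}\label{eq:final}
 c_k\geq e^{-(1+o(1))\beta S(k)}.
\end{equation}
Let $a_2$ be the absolute constant of Lemma~\ref{lem:binom}. Fix $a_0\leq\min(1/8,a_2/4)$ so small that $S(j)\geq0.4j$ for $j\leq a_0\gamma^{-d}$. This fixes $a_1$. Let $K_1$ be a large constant.

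For $k\geq K_1\gamma^{-d}$ we use~\eqref{eq:master} with $m_0=\lceil(1-a_1/2)k\rceil$. Then $t_{m_0}\geq(1+c)\beta S(k)/k$. By~\eqref{eq:cauchy}, $c_k^{m_0}$ is negligible compared with the right side of~\eqref{eq:final}. So is the term $e^{-1.8\beta S(k)}$ in $\Pi$.

\paragraph{Small orders: $k\leq K_1\gamma^{-d}$.}
This range does not depend on $\beta$. By Theorem~\ref{thm:jansen} and Lemma~\ref{lem:gs}, every product in $d_k-b_k$ is exponentially smaller than $b_k$. With~\eqref{eq:mustar} and~\eqref{eq:rhostar}, $c_k=\exp(-\beta(E_k-ke_\infty+o_\beta(1)))$. By Lemma~\ref{lem:gs}, $E_k-ke_\infty=S(k)+O(\delta k)=(1+o(1))S(k)$.

\paragraph{Intermediate orders: $K_1\gamma^{-d}\leq k\leq e^{\beta/25}$.}
We first add single particles. Let $X$ be compact with $N$ particles, $(1-a_1)k\leq N<k$. Fix a large constant $K$. If $K_1$ is large, \eqref{eq:fullball} provides a Euclidean ball of radius $2K/\gamma$ that is so well filled that $\phi_X\geq3/4$ on the concentric ball of radius $K/\gamma$. Slide the smaller ball until it first meets a cell with fewer than $q_0$ particles; this may happen at once. In that cell $\phi_X\geq\frac12-C/K-o(1)$. Replace its content by a standard configuration with one more particle. The result is a cluster, and $U-\mu_*N$ rises by at most $1/100$. The new cluster has at most $k$ occupied cells that could have been used, and $F_\Gamma^\infty(1)=O(\epsilon k)=o_\beta(1)$. Hence
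\[
 \Pi(N)\leq C_\gamma k\,e^{\beta/100}\,\Pi(N+1)\leq e^{\beta/10}\,\Pi(N+1).
\]
For $j\leq j_0$ this gives $\Pi(k-j)\leq e^{\beta S(j)/4}\Pi(k)$. With Lemma~\ref{lem:grow},
\[
 \Pi(k-j)\leq e^{\beta S(j)/2}\,\Pi(k)\quad(0\leq j\leq a_1k),\qquad\Pi(k)\geq e^{-(1+o(1))\beta S(k)}.
\]
In~\eqref{eq:master} we have $n=0$ and $a_\omega e^{G_0}=(1+o_\beta(1))\pi(\omega)$. The terms with $N=k$ contribute $(1+o_\beta(1))\Pi(k)$ to $R^dc_k$. By~\eqref{eq:G1} and the subadditivity of $S$, the other terms contribute in absolute value at most
\[
 2\,\Pi(k)\Bigl[\exp\Bigl(Ck\sum_{j\geq1}e^{-0.4\beta S(j)}\Bigr)-1\Bigr]=o_\beta(1)\,\Pi(k).
\]
This proves~\eqref{eq:final} in this range.

\paragraph{Large orders: $k>e^{\beta/25}$.}
By Lemma~\ref{lem:grow}, $\Pi^*\geq e^{-(1+o(1))\beta S(k)}$. For $m\geq m_0$, Eq.~\eqref{eq:G2} shows that $G(1)$ and $G'(1)$ are within $o_\beta(1)$ of their limits as $m\to\infty$. Put $H=T^ne^{G-G(1)}$. The contribution of $\omega$ to~\eqref{eq:master} is then
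\[
 (1+o_\beta(1))\,\pi(\omega)\,[s^{k-N}]H,\qquad\text{with}\quad N+H'(1)=Y+o_\beta(1).
\]
Let $n_0=\lceil\kappa_1k+k^{1/4}\rceil$. Call $\omega$ \emph{rough} if $n<n_0$, and \emph{smooth} otherwise.

Consider the rough polymers of a size $N\in[m_0,k+n_0]$. Lemma~\ref{lem:marks} compares those coming from non-dilute clusters with markings for which
\[
 Y=N(X)-\tfrac34n_++\tfrac14n_-+O(\epsilon k)\in[N-5n_0,\,N-n_0].
\]
These values are at most $k$, so Lemma~\ref{lem:grow} applies. Dilute clusters are negligible, and $\beta S(5n_0)=o_\beta(1)n_0$. We conclude that
\begin{equation}\label{eq:rough}
 \pi(\text{rough, size }N)\leq\exp\bigl(-n_0/2+a_0\beta S((k-N)_+)\bigr)\,\Pi^*.
\end{equation}
The norm $\sum_j|h_j|e^{\psi(j)/2}$ on power series is submultiplicative. With~\eqref{eq:G2}, it gives $|[s^j]H|\leq e^{n_0/30-\psi(j)/2}$ for rough polymers. Since $a_0\beta S(j)-\psi(j)/2\leq C_\gamma\beta^d$, their total contribution is at most $e^{-n_0/3}\Pi^*$ in absolute value.

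Smooth polymers satisfy the hypotheses of Lemma~\ref{lem:binom}, because $\epsilon k/n_0=o_\beta(1)$. Their contribution can be negative only if $j=k-\lceil Y\rceil\geq k^{1/7}$. By Lemma~\ref{lem:grow}, the negative contributions total at most
\[
 2\sum_{k^{1/7}\leq j\leq a_1k}e^{-a_2\beta S(j)/2}\,\Pi(k-j)\leq\Pi^*/k .
\]
Finally, rough polymers with $k-j_0\leq\lceil Y\rceil\leq k$ have $|N-k|\leq n_0$. So by~\eqref{eq:rough}, the smooth polymers in this range of $Y$ have intensity at least $\Pi^*/2$. Their sizes lie in $(m_0,k]$. Since $j_0+2\leq\sqrt n$, Lemma~\ref{lem:binom} gives $[s^{k-N}]H\geq c/\sqrt k$ for each of them. Altogether $R^dc_k\geq c\,\Pi^*/\sqrt k$, which completes the proof of~\eqref{eq:final}.

\begin{proof}[Proof of Theorems~\ref{thm:cond} and~\ref{thm:main} and Corollary~\ref{cor:radii}]
The Mayer series converges to $\beta p$ for $|z|<z_*$. By Lemma~\ref{lem:ball}, the density jumps at $z_*$ from $\rho_*$ to $1+o(1)$. Hence $z_\sat=z_*$. As all $b_k$ are positive, the density is analytic with positive derivative on $(0,z_*)$. So $f$ is analytic and strictly convex on $(0,\rho_*)$, and it is affine to the right of $\rho_*$. Hence $\rho_\sat=\rho^\may=\rho_*$. Theorem~\ref{thm:cond} now follows from~\eqref{eq:mustar} and~\eqref{eq:rhostar}, and Theorem~\ref{thm:main} from~\eqref{eq:cauchy} and~\eqref{eq:final}.

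Since $S(k)$ is of order $k^\alpha$ with $0<\alpha<1$, the radii of convergence are $z_*$ and $\rho_*$, and all derivatives converge there. The virial expansion represents $f$ on $(0,\rho_*)$ by analyticity. By Pringsheim's theorem, a power series with positive coefficients is singular at the positive end of its disc of convergence.
\end{proof}

\appendix

\section{Surface energy and ground state energies}

\begin{lemma}\label{lem:S}
The bounds~\eqref{eq:P} hold. The function $S$ is non-decreasing and subadditive, and $S(V)=V(\frac12-\chi(\gamma^dV))$. Here $\chi$ is continuous and strictly increasing, and $\chi(s)/s$ is non-increasing. Moreover $\chi(s)\sim J(0)s/2$ as $s\to0$, and $\frac12-\chi(s)\sim\sigma s^{-1/d}$ as $s\to\infty$.
\end{lemma}

\begin{proof}
By the Riesz rearrangement inequality and the bathtub principle~\cite{ll}, the indicator of a ball maximizes $\iint J_\gamma\varrho\varrho$ among functions $0\leq\varrho\leq1$ of given integral. This is the first bound. For $a,b,c\in[0,1]$ we have $a(1-c)\leq a(1-b)+b(1-c)$, so $\vartheta_\varrho$ is subadditive. For $|h|\leq1/(4\gamma)$, average $\vartheta_\varrho(h)\leq\vartheta_\varrho(h')+\vartheta_\varrho(h-h')$ over $|h'|\leq1/(4\gamma)$. This gives $\vartheta_\varrho(h)\leq C\cP(\varrho)$, and subadditivity handles larger $h$.

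We have $\chi(s)=(2s)^{-1}\iint_{B_s\times B_s}J(|x-y|)\dd x\,\dd y$. Thus $2\chi(s)/s$ is an average of $J$, which gives its monotonicity and its limit at $0$. The volume $|B_s\setminus(B_s+h)|$ increases with $s$ and is asymptotic to a constant times $|h|s^\alpha$. Its ratio to $s$ decreases, strictly if $|h|$ is less than the diameter. The remaining claims follow.
\end{proof}

\begin{lemma}\label{lem:gs}
We have $-E_N=(1+O(\delta))(N-1)\chi(\gamma^dN)$ for all $N$. For any constant $K_1\geq1$, if $\delta$ and then $\gamma$ are small,
\[
 E_{m+n+1}<E_{m+1}+E_{n+1}\qquad(1\leq n\leq m\leq K_1\gamma^{-d}).
\]
\end{lemma}

\begin{proof}
For $N$ bounded in terms of $\delta$, both sides of the first claim are asymptotic to $\gamma^dJ(0)\binom N2$ as $\gamma\to0$. For larger $N$, the upper bound on $-E_N$ follows from~\eqref{eq:phi} and~\eqref{eq:P}. For the lower bound, fill the cells closest to the origin with standard configurations of $q_0$ particles.

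Next we show $E_{N+1}\leq E_N-c\min(1,\gamma^dN)$ for $N\geq2$. In a near-minimizer, some particle has $\phi_X\geq c\min(1,\gamma^dN)$. By~\eqref{eq:phi}, a bound of this form holds on a Euclidean ball of radius $c/\gamma$. Slide this ball until it first meets a cell with fewer than $q_0$ particles. If the ball has moved, it is covered by nearly full cells. In either case $\phi_X\geq c\min(1,\gamma^dN)$ in the cell met. Replace its content by a standard configuration with one more particle. By~\eqref{eq:phi}, moving the old particles costs only $C\gamma\ell q\min(1,\gamma^dN)$.

It follows that $E_{m+n+1}-E_{m+1}\leq-cnm\gamma^d/K_1$, while $E_{n+1}\geq-Cn^2\gamma^d$. This proves the second claim for $n\leq am$, with a small $a=a(K_1)$. For $n>am$ it follows from the first claim, because $\chi((1+a/2)s)/\chi(s)$ is bounded away from $1$ on $0<s\leq2K_1$.
\end{proof}

\section{Coefficients of a perturbed binomial}

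The next lemma is a saddle-point estimate in the manner of Hayman~\cite{hayman}. The perturbation need not be analytic beyond the unit circle, so we truncate it.

\begin{lemma}\label{lem:binom}
Let $n\geq e^{\beta/100}$. Let $G$ have real coefficients with $|G_j|\leq\iota ne^{-\psi(j)}$ for $j\geq1$, where $\iota=o_\beta(1)$. Write $H=T^ne^{G-G(1)}=\sum_lH_ls^l$ and $j=l-H'(1)$. There is an absolute constant $a_2>0$ such that for large $\beta$:
\begin{enumerate}
\item $H_l\geq c/\sqrt n$ if $|j|\leq\sqrt n$;
\item $H_l\geq0$ if $j\leq n^{2/3}$;
\item $H_l\geq-e^{-a_2\beta S(j)}$ if $j>n^{2/3}$.
\end{enumerate}
\end{lemma}

\begin{proof}
All constants in this proof are absolute. For $L\in[\sqrt n,\infty]$, let $H^L$ be defined like $H$, with $G$ cut off at degree $L$. Let $0<r\leq e^{\psi(L)/2L}$, where $r\leq1$ if $L=\infty$. As $\psi(i)/i$ is non-increasing,
\[
 \sum_{1\leq i\leq L}i^3|G_i|r^i\leq C\iota nr .
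\]
Hence $\Psi(\varphi)=\log H^L(re^{\mathrm i\varphi})$ inherits the following bounds from $T^n$, for $|\varphi|\leq\pi$:
\[
 -\Psi''(0)\asymp nr,\qquad|\Psi'''|\leq Cnr,\qquad\operatorname{Re}\bigl(\Psi(\varphi)-\Psi(0)\bigr)\leq-cnr\varphi^2 .
\]
Suppose $r$ solves $r(H^L)'(r)/H^L(r)=l$. Then $l\asymp nr$. Laplace's method in Cauchy's integral gives, for $l$ above an absolute constant $l_0$,
\begin{equation}\label{eq:saddle}
 H_l^L\asymp r^{-l}H^L(r)/\sqrt l .
\end{equation}
With $L=\infty$ this proves $H_l>0$ for $l_0\leq l\leq H'(1)$. For $l<l_0$ we have $H_l/H_0=(n/3+G_1)^l/l!+O(n^{l-1})>0$.

Now let $j\geq-\sqrt n$ and $L=\max(j,\sqrt n)$. On the unit circle $|H^L|\leq1$, so
\[
 |H_l-H_l^L|\leq C\sum_{i>L}|G_i|\leq e^{-\psi(L)/2}.
\]
Also $(H^L)'(1)=H'(1)+o_\beta(1)$. Let $a>0$ be a small absolute constant.

If $j^2\leq an\psi(L)$, the saddle point has $|\log r|\leq C(|j|+1)/n$ and lies in the permitted range. By~\eqref{eq:saddle} and the convexity of $\log H^L$ in $\log r$, we get $H_l^L\geq cn^{-1/2}e^{-Cj^2/n}$. This is much larger than $e^{-\psi(L)/2}$. So $H_l>0$, and claim~1 follows.

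If $j^2>an\psi(L)$, then $L=j$. Moreover $j>n^{2/3}$, because $a\psi(j)\geq\sqrt j$. Take $r=e^t$ with $t=a'\psi(j)/j$ and $a'$ small in terms of $a$. Then $|H_l^L|\leq2e^{-tj+Cnt^2}\leq2e^{-tj/2}$. Since $\psi(j)=\beta S(j)/2$ in this range, claims~2 and~3 follow.
\end{proof}

\end{document}
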